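# Undecidability of the quantum capacity of stabiliser programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum capacity of a channel is the best rate at which error-correcting codes can carry quantum information through it. We prove that no algorithm decides whether a given finite-dimensional memoryless channel has capacity greater than one qubit per use. This holds even for channels implemented by stabiliser programs with classical branching, and in every prime dimension. The proof represents Pauli noise by subspaces over a finite field, so that exchanging the receiver with the environment becomes symplectic complementation. With this calculus we compile a nonlocal game into a channel and apply MIP\* = RE. We also show that the block length needed to exceed a given rate has no computable bound, and that the quantum capacity with symmetric side channels cannot be approximated by any algorithm.

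## 1 Introduction

A basic task in quantum error correction is to determine whether a given noise model admits codes beyond a given rate. For classical memoryless noise, the best rate is the value of a finite-dimensional convex optimisation. For quantum noise, the capacity theorem [7, 13, 18] gives a supremum over all block lengths. Blocks of length one do not suffice [8], and longer blocks are still improving the known bounds for the depolarising channel [1].

Wolf, Cubitt and Pérez-García [22] asked whether questions of this kind are decidable. Cubitt et al. [6] showed that no fixed block length detects the capacity of every channel. Their channels grow with the block length, so a bound in terms of the dimension remained possible.

Undecidability is known for other communication models. These include channels with memory [9], channels with two entangled senders [12], and an assisted one-shot zero-error capacity [3]. For the quantum capacity itself, the strongest earlier lower bound that we know of is QMA-hardness, due to Bhattacharyya, Mehta and Zhao [3].

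In this article, we show that deciding whether the quantum capacity exceeds one is equivalent to the halting problem. The proof combines three lines of research:

1. *The symplectic description of stabiliser programs.* Booth and Comfort [4] represent stabiliser channels and codes as affine coisotropic relations, where inclusion expresses coarse-graining. We work with subspaces of the same phase space to compute entropies by linear algebra.
2. *Capacities with side information.* Smith, Smolin and Winter [19] and Cross, Li and Smith [5] bound the capacity by expressions that involve one channel use and a side system of unbounded dimension.
3. *Nonlocal games.* Ji, Natarajan, Vidick, Wright and Yuen [10] reduce the halting problem to approximating the entangled value of a game.

We construct a channel for which a side system is useful only if it contains a good strategy for a game. We then let the channel deliver such side systems itself, at no cost in rate:

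$$
\text{Turing machine}\ \xrightarrow{\ [10]\ }\ \text{game}\ \xrightarrow{\ \text{twirls and tests}\ }\ \text{rate with side information}\ \xrightarrow{\ \text{stabiliser codes}\ }\ \text{capacity}.
$$

**Outline.** Section 2 recalls the capacity theorem and introduces the *gain* of a channel with side information. Section 3 computes gains in symplectic terms. Section 4 uses stabiliser codes to deliver side information. Section 5 compiles a game into a program, and section 6 completes the reduction.

**Contributions.** We prove the following.

- Theorem 21: each Turing machine can be compiled into a stabiliser program whose capacity is greater than $1$ if the machine halts, and exactly $1$ otherwise.
- Corollary 22: no computable function of the channel bounds the block length needed to exceed rate $1$. It is also undecidable whether the capacity equals its single-letter lower bound.
- Corollary 23: the quantum capacity with symmetric side channels is uncomputable.

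The excess over $1$ in theorem 21 can be extremely small. Our results therefore do not settle whether the unassisted capacity can be *approximated*. Nor do they cover the threshold $0$.

## 2 Preliminaries: capacities and side information

In this section, we fix the class of channels and introduce the quantity that controls their capacities.

**Notation.** Fix a prime $p$, possibly $2$. A **qupit** is a system with state space $\mathbb C^p$. All systems are finite-dimensional, and entropies and rates use logarithms to base $p$. We write $H$ for the von Neumann entropy and $H(A|C)=H(AC)-H(C)$. Standard entropy inequalities are used as in [21].

### 2.1 Programs and their capacities

**Definition 1.** A **branching stabiliser program** is a finite circuit of preparations of $|0\rangle$, Clifford gates, computational basis measurements, discards, and coin tosses with rational probabilities. Each instruction may depend on all earlier classical outcomes.

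We identify a program with the channel it implements. The language of [4] is more restrictive, since only its Pauli gates are classically controlled. We call the programs of that language with affine classical operations **affine programs**.

Let $\mathcal N$ be a channel with Stinespring dilation $A\to BE$, where $B$ is the output and $E$ is the environment. Its **coherent information** on an input $\rho$ is $I_c(\mathcal N;\rho)=H(B)-H(E)$. The Araki–Lieb inequality gives $|I_c(\mathcal N;\rho)|\le H(\rho)$. Put $Q^{(1)}(\mathcal N)=\max_\rho I_c(\mathcal N;\rho)$.

**Theorem 2** ([7, 13, 18]). *The quantum capacity of $\mathcal N$ is $Q(\mathcal N)=\sup_{n\ge1}\frac1nQ^{(1)}(\mathcal N^{\otimes n})$.*

### 2.2 The gain of a channel

**Definition 3.** Let $\rho$ be a state on the input $A$ and a **side system** $C$. The **gain** of $\mathcal N$ on $\rho$ is
$$
G(\mathcal N;\rho)=H(BC)-H(EC).
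$$

The gain does not depend on the choice of dilation. Its supremum is the *completely coherent information* of [5]. The following chain rule is the standard reason that this supremum bounds the capacity.

**Lemma 4.** *For every input $\rho$ of $\mathcal N_1\otimes\dots\otimes\mathcal N_n$, there are states $\rho_i$ with side systems $C_i=B_1\cdots B_{i-1}E_{i+1}\cdots E_n$ such that*
$$
I_c(\mathcal N_1\otimes\dots\otimes\mathcal N_n;\rho)=\sum_{i=1}^nG(\mathcal N_i;\rho_i).
$$

*Proof.* Apply every dilation except the $i$th to $\rho$, and let $\rho_i$ be the marginal on $A_iC_i$. The $i$th summand is
$$
H(B_1\cdots B_iE_{i+1}\cdots E_n)-H(B_1\cdots B_{i-1}E_i\cdots E_n),
$$
so the sum telescopes. ∎

A choice between branches is **announced** if the index of the branch is included in the output.

**Lemma 5.** *Suppose that $\mathcal N$ obtains an index $j$, either by tossing a coin or by measuring a separate input register in the computational basis. Suppose that it announces $j$ and applies $\mathcal N_j$ to the remaining input. Then*
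$$
G(\mathcal N;\rho)=\sum_j\Pr(j)\,G(\mathcal N_j;\rho_j),
$$
*where $\rho_j$ is the state of the remaining input and the side system, conditioned on $j$.*

*Proof.* Choose a dilation that writes $j$ into both $B$ and $E$. The states of $BC$ and $EC$ are then block diagonal with the same weights. The entropy of $j$ cancels in the difference. ∎

## 3 The gain of affine programs

We study Pauli noise that is uniformly distributed over a subspace, from two points of view:

1. as an averaging map, which gives an entropy inequality;
2. in a symplectic basis, which identifies what the environment receives.

### 3.1 The Hilbert space picture

Let $V=\mathbb F_p^{2n}$ be the phase space of $n$ qupits, with the form $\omega((x,z),(x',z'))=x\cdot z'-z\cdot x'$. Write $W_{(x,z)}=X^xZ^z$ for the Pauli operators and $T^\omega$ for the symplectic complement of a subspace $T$. Phases of Pauli operators play no role below, so the case $p=2$ needs no special treatment.

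**Definition 6.** The **twirl** over a subspace $T\subseteq V$ is the affine program
$$
\mathcal D_T(\rho)=\frac1{|T|}\sum_{t\in T}W_t\rho W_t^\dagger.
$$
Given a state $\rho$ on the $n$ qupits and a side system $C$, let $h(T)$ be the entropy of the $n$ qupits conditioned on $C$, in the state $\mathcal D_T(\rho)$.

**Lemma 7.** *The function $h$ is monotone under inclusion, satisfies $h(V)=n$, and is submodular:*
$$
h(T+T')+h(T\cap T')\le h(T)+h(T').
$$

*Proof.* Twirls are self-adjoint and satisfy $\mathcal D_T\mathcal D_{T'}=\mathcal D_{T+T'}$. The twirl $\mathcal D_V$ replaces the input by the maximally mixed state, so $h(V)=n$.

Let $S\subseteq T$. The twirl $\mathcal D_T$ fixes $\log\mathcal D_T(\rho)$, taken on its support. Hence $h(T)-h(S)$ equals the relative entropy $D(\mathcal D_S(\rho)\,\|\,\mathcal D_T(\rho))$, which is nonnegative.

Now take $S=T\cap T'$ and apply $\mathcal D_{T'}$ to both arguments. Data processing gives $h(T+T')-h(T')\le h(T)-h(T\cap T')$. ∎

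### 3.2 The symplectic picture

In the semantics of [4], the twirl $\mathcal D_T$ is the coisotropic relation $\{(v,v+t)\mid v\in V,\ t\in T\}$. Thus the receiver sees phase space modulo $T$. The next result expresses that the environment sees it modulo $T^\omega$.

**Proposition 8.** *For every subspace $T\subseteq V$,*
$$
G(\mathcal D_T;\rho)=h(T)-h(T^\omega)+n-\dim T.
$$

*Proof.* Choose a symplectic basis adapted to $T$, and implement the change of basis by a Clifford unitary. The input then splits into registers $A_1,A_2,A_3$ of $n_1,n_2,n_3$ qupits, where:

- $T$ is spanned by all Paulis on $A_1$ and the $Z$-type Paulis on $A_2$;
- $T^\omega$ is spanned by all Paulis on $A_3$ and the $Z$-type Paulis on $A_2$.

Let $y$ be the outcome of measuring $A_2$ in the computational basis. One dilation of $\mathcal D_T$ gives $yA_3$ to the receiver and $yA_1$ to the environment, and shares $n_1$ fresh maximally entangled pairs between them. Therefore
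$$
G(\mathcal D_T;\rho)=H(yA_3|C)-H(yA_1|C)=\bigl(h(T)-n_1\bigr)-\bigl(h(T^\omega)-n_3\bigr).
$$
Finally, $\dim T=2n_1+n_2$, so $n_3-n_1=n-\dim T$. ∎

This splitting into depolarised, measured and noiseless qupits is well known [14].

**Example 9.** The identity is $\mathcal D_0$ and has gain $h(0)$. Complete dephasing is the twirl over a Lagrangian subspace, so its gain is always $0$.

More generally, if $T\subseteq T^\omega$ then $G(\mathcal D_T;\rho)\le n-\dim T$. Equality holds for the maximally mixed input with trivial side system. In particular, dephasing all but one qupit has gain at most $1$, and its coherent information attains $1$.

### 3.3 A relation that penalises coherence

Our reduction needs an input register that behaves classically. The channel cannot always measure it, since the register would then contribute nothing to the rate. Instead, we arrange that coherence lowers the gain.

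Let the input consist of a data register $A$ and a key register $K$, each of $m$ qupits, so that $V=V_A\oplus V_K$. Let $w\in\mathbb F_p^m$ denote the outcome of measuring $A$ in the computational basis, and put
$$
\kappa=H(w|C)-H(A|C)\ge0.
$$
Call a state on $AKC$ **standard** if it has the form
$$
\sum_w|w\rangle\langle w|_A\otimes\frac{1_K}{p^m}\otimes\sigma_w,
$$
where the $\sigma_w$ are positive operators on $C$. Standard states have $\kappa=0$.

Let $U\subseteq V$ be the $m$-dimensional subspace corresponding to the operators $Z^z_A\otimes Z^z_K$, for $z\in\mathbb F_p^m$.

**Proposition 10.** *For every state $\rho$ on $AKC$,*
$$
G(\mathrm{id};\rho)\le m+H(w|C)\qquad\text{and}\qquad G(\mathrm{id};\rho)+G(\mathcal D_{U^\omega};\rho)\le m-\kappa.
$$
*Both are equalities for standard states.*

*Proof.* The first claim is $H(AK|C)\le m+H(A|C)\le m+H(w|C)$, and both steps are equalities for standard states.

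For the second, apply proposition 8 with $n=2m$ and $\dim U^\omega=3m$:
$$
G(\mathrm{id};\rho)+G(\mathcal D_{U^\omega};\rho)=\bigl(h(U^\omega)-m\bigr)-\bigl(h(U)-h(0)\bigr).
$$
The first bracket is at most $m$. Since $U\cap V_K=0$, lemma 7 gives
$$
h(U)-h(0)\ \ge\ h(U+V_K)-h(V_K)=\kappa.
$$
The last equality holds because twirling over $U+V_K$ depolarises $K$ and dephases $A$.

A standard state is fixed by $\mathcal D_{V_K}$, so $h(T)=h(T+V_K)$ for every $T$. The second bracket is then exactly $\kappa$. Also $U^\omega+V_K=(U\cap V_A)^\omega=V$, so the first bracket is exactly $m$. ∎

## 4 Stabiliser codes and side information

A large gain need not be an achievable rate, because the side system has to be transmitted. Smith, Smolin and Winter [19] transmit it through a symmetric channel of unbounded dimension, an idea that also underlies superactivation [20]. In this section, we show that many copies of one fixed two-qupit channel suffice.

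**Definition 11.** The **exchange channel** $\mathcal S$ takes two qupits and tosses an announced fair coin. It outputs the qupit selected by the coin and discards the other.

The two branches have opposite gains. By lemma 5,
$$
G(\mathcal S;\rho)=0\quad\text{for every }\rho.\tag{1}
$$

A stabiliser code that encodes $b\ge1$ qupits into $n$ is described by a coisotropic subspace $L\subseteq\mathbb F_p^{2n}$ of dimension $n+b$. Its stabilisers correspond to $L^\omega$. Call $J\subseteq\{1,\dots,n\}$ **sufficient** if no nonzero vector of $L$ is supported on the complement $J^c$. The following is a form of the usual random coding argument for erasures [2].

**Lemma 12.** *Fix $b\ge1$.*

1. *There are codes of length $n$ for which a uniformly random set $J$ is sufficient with probability $\pi_n$, where $\pi_n\to\frac12$. The sets $J$ and $J^c$ are never both sufficient.*
2. *Suppose that $J$ is sufficient. Up to an isometry into the qupits in $J$, the encoder leaves its input on the $J$ side and adjoins a fixed pure state shared between the two sides.*

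*Proof.* If $J$ is sufficient, then counting dimensions gives $n+b+2|J^c|\le2n$, so $|J|>n/2$. Hence $J^c$ is not sufficient, and $\pi_n\le\frac12$.

Choose $L$ uniformly at random. The symplectic group is transitive on nonzero vectors, so each of them lies in $L$ with probability at most $p^{b-n}$. A fixed $J$ therefore fails to be sufficient with probability at most
$$
p^{2|J^c|+b-n}=p^{\,b-(2|J|-n)}.
$$
By the central limit theorem, a random $J$ has $2|J|-n\ge n^{1/4}$ with probability tending to $\frac12$. Averaging over $L$ proves the first part.

For the second part, every nontrivial Pauli supported on $J^c$ fails to commute with some stabiliser. Its compression to the codespace is therefore zero. It follows that encoding and then discarding $J$ is the constant channel with maximally mixed output. A minimal dilation of that channel keeps the input and adjoins a maximally entangled state. The claim follows from the uniqueness of Stinespring dilations. ∎

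**Proposition 13.** *Let $\mathcal N$ have input $A$, and let $\rho$ be a state on $ACF$. Then*
$$
\liminf_{n\to\infty}Q^{(1)}(\mathcal N\otimes\mathcal S^{\otimes n})\ \ge\ \tfrac12\bigl(G(\mathcal N;\rho_{AC})+G(\mathcal N;\rho_{AF})\bigr).
$$

*Proof.* Embed each of $C$ and $F$ into $b$ qupits. Using the code of lemma 12, encode $C$ into the first inputs of the $n$ exchange channels and $F$ into their second inputs. Send $A$ through $\mathcal N$.

Let $J$ be the set of exchange channels that output their first qupit. The receiver holds the $J$-part of the first block, and the environment holds the $J$-part of the second. By lemma 5, the coherent information is an average over $J$, with three cases.

- If $J$ is sufficient, then up to local isometries the receiver holds $BC$, the environment holds $EF$, and they share an independent pure state. The contribution is $H(BC)-H(EF)$.
- If $J^c$ is sufficient, the contribution is likewise $H(BF)-H(EC)$.
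- Otherwise, the contribution is at least $-H(\rho)$.

The coherent information is thus at least
$$
\pi_n\bigl(G(\mathcal N;\rho_{AC})+G(\mathcal N;\rho_{AF})\bigr)-(1-2\pi_n)H(\rho).
$$
Let $n\to\infty$. ∎

## 5 Measurement and nonlocal games

We now add branches that apply non-affine functions to measurement outcomes. We first express a game in terms of conditional entropies, and then realise that expression as a gain.

### 5.1 Nonlocal games

A **game** consists of disjoint finite question sets $X_1,X_2$, a finite answer set, a rational distribution $\mu$ on $X_1\times X_2$, and a winning predicate. A **strategy** consists of a finite-dimensional bipartite state and a local measurement for each question. A **losing pair** is a pair $((x,a),(y,b))$ such that $\mu(x,y)>0$ and the answers $a,b$ to the questions $x,y$ lose.

**Theorem 14** (MIP\* = RE [10]). *There is an algorithm that maps each Turing machine $M$ to a game with the following properties.*

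1. *If $M$ halts, there are projective measurements $(P_{x,a})_a$ on a common space $\mathbb C^d$, one for each $x\in X_1\cup X_2$, such that $P_uP_v=0$ for every losing pair $(u,v)$.*
2. *If $M$ does not halt, every strategy wins with probability at most $\frac12$.*

Part 1 is the usual synchronous form of completeness. The perfect strategies of [10] are projective and consistent, so their projectors commute with the reduced state. Restricting to an eigenspace with nonzero eigenvalue gives the form above.

Add questions that are never asked and answers that always lose. We may then assume that $X_1\cup X_2=\mathbb F_p^k$ and that the answer set is $\mathbb F_p^l$, with $k,l\ge1$. Put
$$
m=k+l,\qquad q=p^k,\qquad\gamma=p^{-8m-21}.
$$
We read a vector $w\in\mathbb F_p^m$ as a question and an answer, $w=(x,a)$.

### 5.2 Strategies as side information

For each losing pair $e=(u,v)$, let $g_e:\mathbb F_p^m\to\mathbb F_p^m$ send $v$ to $u$ and fix every other vector.

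**Definition 15.** The **defect** of a state $\sum_w|w\rangle\langle w|\otimes\sigma_w$, where $w=(x,a)$, is
$$
\Delta=\bigl(k-H(x|C)\bigr)+H(w|xC)+\sum_eH(w\,|\,g_e(w)\,C).
$$

Every term is nonnegative. Zero defect means that the question is uniform and hidden from $C$, that $C$ reveals the answer once the question is known, and that $C$ distinguishes the two members of every losing pair. This is an entropic version of the projective packings of Mančinska, Roberson and Varvitsiotis [15]. A related robust reduction between games appears in [16].

**Lemma 16.** *If $M$ halts, some state has defect $0$.*

*Proof.* Take $\sigma_w=P_w/(qd)$. Then $\sum_a\sigma_{x,a}=1/(qd)$ for every $x$, so $H(x|C)=k$. Distinct answers to one question have orthogonal supports, and so do the two members of a losing pair. The other terms therefore vanish. ∎

For the converse, we use Pinsker's inequality and three other standard facts.

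- *Guessing* [11]. The optimal probability of guessing a classical variable $y$ from $C$ is at least $p^{-H(y|C)}$. The error probability is thus at most $H(y|C)\ln p$. For two outcomes, the optimal measurement can be taken to be projective.
- *Gentle measurement* [21]. If $\tau\ge0$, $\operatorname{Tr}\tau\le1$ and $\Pi$ is a projector, then $\|\tau-\Pi\tau\Pi\|_1\le2\sqrt{\operatorname{Tr}(1-\Pi)\tau}$.
- *The Powers–Størmer inequality* [17]. If $\tau,\tau'\ge0$, then $\|\sqrt\tau-\sqrt{\tau'}\|_2^2\le\|\tau-\tau'\|_1$.

**Lemma 17.** *If some state with side system $C$ has defect at most $\gamma$, then a strategy of local dimension $p^l\dim C$ wins with probability greater than $\frac12$.*

*Proof.* Put $\varepsilon=p^{-8m-20}$, so that $\gamma\ln p\le\varepsilon$. Write $\sigma^x=\sum_a\sigma_{x,a}$ and $\sigma=\sum_x\sigma^x$.

The first term of the defect is the relative entropy between the state of $xC$ and $(1/q)\otimes\sigma$. Pinsker's inequality gives
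$$
\|q\sigma^x-\sigma\|_1\le q\sqrt{2\varepsilon}\quad\text{for every }x.\tag{2}
$$
The second term gives measurements $(R_{x,a})_a$ such that
$$
\sum_w\operatorname{Tr}(1-R_w)\sigma_w\le\varepsilon.\tag{3}
$$
By Naimark's theorem, we may take them all to be projective after adjoining to $C$ a pure ancilla of dimension $p^l$.

For a losing pair $e=(u,v)$, the corresponding term of the defect is $\Pr(w\in\{u,v\})$ times the entropy of $w$ given $C$ on that event. Hence there is a projector $\Pi$ with
$$
\operatorname{Tr}(1-\Pi)\sigma_u+\operatorname{Tr}\Pi\sigma_v\le\varepsilon.\tag{4}
$$

Put $s=\sqrt\sigma$ and $s_u=\sqrt{q\sigma_u}$, so that $\|s\|_2=1$ and $\|s_u\|_2\le\sqrt q$. We claim that
$$
\|R_us-s_u\|_2\le4\sqrt q\,\varepsilon^{1/4}\quad\text{for every }u=(x,a).\tag{5}
$$
Write $R=R_u$ and define
$$
\sigma'=qR\sigma_uR+q(1-R)(\sigma^x-\sigma_u)(1-R).
$$
By (3), both $\operatorname{Tr}(1-R)\sigma_u$ and $\operatorname{Tr}R(\sigma^x-\sigma_u)$ are at most $\varepsilon$. Gentle measurement and (2) give
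$$
\|\sigma-\sigma'\|_1\le6q\sqrt\varepsilon\qquad\text{and}\qquad\|qR\sigma_uR-q\sigma_u\|_1\le2q\sqrt\varepsilon.
$$
Since $\sigma'$ is block diagonal, $R\sqrt{\sigma'}=\sqrt{qR\sigma_uR}$. Applying the Powers–Størmer inequality twice,
$$
\|Rs-s_u\|_2\le\|s-\sqrt{\sigma'}\|_2+\|\sqrt{qR\sigma_uR}-s_u\|_2\le(\sqrt6+\sqrt2)\sqrt q\,\varepsilon^{1/4}.
$$
This proves (5).

Let the players share the unit vector $\sum_{i,j}s_{ij}|i\rangle|j\rangle$. The first player uses the measurements $(R_{x,a})_a$, and the second uses the transposes of $(R_{y,b})_b$. Given its questions, a losing pair $(u,v)$ occurs with probability $\operatorname{Tr}(R_usR_vs)$.

By (4) and the Cauchy–Schwarz inequality,
$$
\operatorname{Tr}(s_us_v)\le\|s_u\|_2\|\Pi s_v\|_2+\|s_u(1-\Pi)\|_2\|s_v\|_2\le2q\sqrt\varepsilon.
$$
Together with (5), this gives
$$
\operatorname{Tr}(R_usR_vs)\le\operatorname{Tr}(s_us_v)+\|R_us-s_u\|_2\|R_vs\|_2+\|s_u\|_2\|R_vs-s_v\|_2\le10q\,\varepsilon^{1/4}.
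$$
Each pair of questions has $p^{2l}$ pairs of answers. The strategy therefore loses with probability at most $10p^{2m}\varepsilon^{1/4}=10p^{-5}<\frac12$. ∎

### 5.3 Compiling a game into a program

We return to the registers $A$ and $K$ of section 3.3. Given $g:\mathbb F_p^m\to\mathbb F_p^m$, the **test** $\mathcal T_g$ measures $A$ and, on outcome $w$, replaces it by $|g(w)\rangle$. It leaves $K$ untouched.

**Lemma 18.** *For every state $\rho$ on $AKC$,*
$$
G(\mathcal T_g;\rho)\le m-H(w\,|\,g(w)\,C)+\kappa,
$$
*with equality for standard states.*

*Proof.* Use the dilation $|w\rangle_A|z\rangle_K\mapsto|g(w),z\rangle_B|w\rangle_E$. Subadditivity gives $H(BC)\le m+H(g(w)\,C)$.

The state of $EC$ is obtained from that of $AC$ by pinching along the fibres of $g$. Pinching does not decrease entropy, so $H(EC)\ge H(AC)=H(wC)-\kappa$.

Subtracting gives the claim. Both estimates are equalities for standard states. ∎

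Let $g_1,\dots,g_t$ list the functions $g_e$, together with two copies of $(x,a)\mapsto(x,0)$. Since $H(w|C)=H(x|C)+H(w|xC)$,
$$
H(w|C)-\sum_{j=1}^tH(w\,|\,g_j(w)\,C)=k-\Delta.\tag{6}
$$

**Definition 19.** Put $\lambda=(2t+1)m+k$ and $\theta=1/(\lambda-\gamma)$. The **game program** $\mathcal G_M$ acts on $AK$ by making an announced random choice between the following branches.

| Branch | Probability |
|---|---|
| the identity | $(t+1)\theta$ |
| the twirl $\mathcal D_{U^\omega}$ | $t\theta$ |
| the test $\mathcal T_{g_j}$, for each $j=1,\dots,t$ | $\theta$ |
| complete dephasing | $1-(3t+1)\theta$ |

The last entry is nonnegative, because $m\ge2$ and $k\ge1$ give $\lambda-\gamma\ge4t+2$.

**Proposition 20.** *Let $\rho$ be a state on $AKC$, and let $\Delta$ be the defect of the induced state on $wC$. Then*
$$
G(\mathcal G_M;\rho)\le\frac{\lambda-\Delta}{\lambda-\gamma},
$$
*with equality for standard states.*

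*Proof.* Apply lemma 5. Complete dephasing contributes nothing. Pair the twirl with $t$ of the $t+1$ units of weight on the identity. Proposition 10 and lemma 18 then give
$$
\theta^{-1}G(\mathcal G_M;\rho)\le\bigl(m+H(w|C)\bigr)+t(m-\kappa)+\sum_{j=1}^t\bigl(m-H(w\,|\,g_j(w)\,C)+\kappa\bigr).
$$
The terms in $\kappa$ cancel, and by (6) the remainder is $\lambda-\Delta$. Every estimate used is an equality for standard states. ∎

## 6 Case study: a program for the halting problem

A side system of zero defect may be enormous, so delivering it may take many channel uses. To avoid losing rate on those uses, we let the sender bypass the game. Sender-controlled switches are also used in [6].

### 6.1 The program

Let $\mathcal B$ dephase all but one of the $2m$ qupits of $AK$. Let $\mathcal W_M$ measure an additional input qupit and announce the outcome. It then applies $\mathcal G_M$ to $AK$ if the outcome is $0$, and $\mathcal B$ otherwise. Define
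$$
\mathcal N_M=\mathcal W_M\otimes\mathcal S.
$$

This is a branching stabiliser program, and it can be computed from $M$. Each of its twirls is a pinching in the computational basis followed by a uniformly random translation from a subspace. Its Choi matrix therefore has rational entries.

### 6.2 Its capacity

**Theorem 21** (Undecidability). *If $M$ halts, then $Q(\mathcal N_M)>1$. Otherwise, $Q(\mathcal N_M)=1$. Consequently, deciding whether a branching stabiliser program has quantum capacity greater than $1$ is complete for the recursively enumerable sets.*

*Proof.* By example 9, selecting $\mathcal B$ and sending a pure state through $\mathcal S$ gives $Q^{(1)}(\mathcal N_M)\ge1$.

Suppose that $M$ does not halt. By theorem 14 and lemma 17, every state has defect greater than $\gamma$. Proposition 20 shows that every gain of $\mathcal G_M$ is at most $1$. The same holds for $\mathcal B$ by example 9, and hence for $\mathcal W_M$ by lemma 5.

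Apply lemma 4 to the $2n$ factors of $\mathcal N_M^{\otimes n}$. The exchange channels contribute $0$ by (1). Hence $Q^{(1)}(\mathcal N_M^{\otimes n})\le n$ for every $n$, and $Q(\mathcal N_M)=1$.

Now suppose that $M$ halts. Take the state of lemma 16, and write $\sigma_w=\Pr(w)\,\tau_w$ with $\tau_w$ a density operator. Since $w$ is classical, the sender can prepare two copies of the side system:
$$
\rho=\sum_w\Pr(w)\,|w\rangle\langle w|_A\otimes\frac{1_K}{p^m}\otimes(\tau_w)_C\otimes(\tau_w)_F.
$$
The marginals on $AKC$ and $AKF$ are standard and have defect $0$. By proposition 20, both have gain $\lambda/(\lambda-\gamma)>1$. Proposition 13 gives an $n$ such that
$$
Q^{(1)}(\mathcal G_M\otimes\mathcal S^{\otimes n})>1.
$$
Use $\mathcal N_M$ a total of $n$ times, selecting $\mathcal G_M$ once and $\mathcal B$ on the other $n-1$ uses. Coherent information is additive on product inputs, so
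$$
Q^{(1)}(\mathcal N_M^{\otimes n})\ge Q^{(1)}(\mathcal G_M\otimes\mathcal S^{\otimes n})+(n-1)>n.
$$
Theorem 2 gives $Q(\mathcal N_M)>1$.

Finally, the set of programs with $Q>1$ is recursively enumerable. One enumerates block lengths and inputs with rational real and imaginary parts, and evaluates their coherent information to increasing precision. ∎

The threshold $1$ can be replaced by any fixed positive rational $r$. Write $r=j+r'$, with $j$ a nonnegative integer and $0<r'\le1$. Run each of $\mathcal G_M$ and $\mathcal B$ with announced probability $r'$, dephasing completely otherwise, and adjoin $j$ noiseless qupits. This multiplies the gains of both programs by $r'$ and adds $j$ to the rate, so the same proof applies.

### 6.3 Block lengths and assisted capacities

**Corollary 22.** *For branching stabiliser programs:*

1. *There is no computable function $f$ such that $Q(\mathcal N)>1$ implies $Q^{(1)}(\mathcal N^{\otimes n})>n$ for some $n\le f(\mathcal N)$.*
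2. *It is undecidable whether $Q(\mathcal N)=Q^{(1)}(\mathcal N)$.*

*Proof.* Let $D$ be a computable bound on the output and environment dimensions of $\mathcal W_M$ and $\mathcal S$. Suppose that $Q^{(1)}(\mathcal N_M^{\otimes n})>n$. By lemmas 4 and 5, equation (1) and example 9, the program $\mathcal G_M$ has gain greater than $1$ on some state with $\dim C\le D^{2n}$. Proposition 20 and lemma 17 then imply:

> $(\ast_n)$ Some strategy of local dimension at most $p^lD^{2n}$ wins with probability greater than $\frac12$.

For given $M$ and $n$, this is a first-order statement about the real field, so it is decidable by Tarski's theorem. By theorem 14, it implies that $M$ halts.

If $f$ existed, then $M$ would halt exactly when $(\ast_{f(\mathcal N_M)})$ holds. This would decide the halting problem, which proves part 1.

For part 2, first test $(\ast_1)$. If it holds, then $M$ halts. If it fails, then $Q^{(1)}(\mathcal N_M)=1$, and theorem 21 shows that $M$ halts exactly when $Q(\mathcal N_M)\ne Q^{(1)}(\mathcal N_M)$. ∎

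In particular, the supremum in theorem 2 cannot be truncated at any computable function of the input and output dimensions.

Smith, Smolin and Winter [19] prove that the quantum capacity assisted by arbitrary symmetric channels is
$$
Q_{ss}(\mathcal N)=\sup\ \tfrac12\bigl(H(R|EF)-H(R|BF)\bigr).
$$
The supremum is over states on the input $A$ and two further systems $R$ and $F$. Purifying such a state with a system $C$ turns this into
$$
Q_{ss}(\mathcal N)=\sup_{\rho_{ACF}}\ \tfrac12\bigl(G(\mathcal N;\rho_{AC})+G(\mathcal N;\rho_{AF})\bigr).
$$

**Corollary 23.** *No algorithm takes a branching stabiliser program $\mathcal N$ and a rational $\delta>0$, and returns $Q_{ss}(\mathcal N)$ to within $\delta$. The same holds for the completely coherent information $\sup_\rho G(\mathcal N;\rho)$.*

*Proof.* By proposition 20 and the proof of theorem 21, both quantities equal $\lambda/(\lambda-\gamma)$ for $\mathcal G_M$ if $M$ halts. Both are at most $1$ otherwise. The gap $\gamma/(\lambda-\gamma)$ is computable from $M$, so an approximation to within a third of it would decide whether $M$ halts. ∎

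## 7 Conclusion

We have shown that it is undecidable whether the quantum capacity of a memoryless channel exceeds a prescribed positive rational rate. The channels involved are stabiliser programs. The undecidability enters through their optimal codes, which may have to contain strategies for nonlocal games.

Symplectic linear algebra is used in two places. It describes the subspace whose twirl cancels the advantage of coherent inputs, and it describes the codes that deliver side information through a fixed channel.

Three questions remain open. The first is whether $Q$ can be approximated: our codes play the game once per block, so their excess rate shrinks as the strategy grows. The second is whether positivity of $Q$ is decidable. The third is whether theorem 21 holds for Pauli channels, which would require replacing the switch and the non-affine tests by random affine relations.
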